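# Supercritical sharpness and exponential φ-mixing for the contact process on transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bethuelsen proved that finite projections of the upper stationary contact process on a graph of bounded degree are φ-mixing when $\lambda>\lambda_c(\mathbb N)$, with no rate. We prove exponential φ-mixing on every transitive graph $G$, in the entire supercritical regime $\lambda>\lambda_c(G)$. The main step is the bound $P(t<\tau^A<\infty)\le e^{-c(t+|A|)}$ for the extinction time $\tau^A$ of the process started from $A$. On general graphs of bounded degree we prove an exponential rate for $\lambda>\lambda_c(\mathbb N)$, and we show that this threshold cannot be lowered.

## 1. Introduction

Throughout, $G=(V,E)$ is an infinite connected graph with degrees at most $D$. In the contact process, an infected vertex recovers at rate 1 and infects each neighbour at rate $\lambda$. Let $\eta^A_t$ be the infected set at time $t$ when the initial set is $A$, and let $\tau^A$ be the extinction time. Let $\lambda_c(G)$ be the threshold for global survival, and let $(\bar\eta_t)_{t\in\mathbb R}$ be the upper stationary process.

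For a finite nonempty set $\Delta\subset V$, put
$$d_\Delta(t)=\sup_{H,B}|P(B\mid H)-P(B)|.$$
Here $H$ has positive probability and is determined by $(\bar\eta_s\cap\Delta)_{s\le0}$, and $B$ is determined by $(\bar\eta_s\cap\Delta)_{s\ge t}$. The projection onto $\Delta$ is *φ-mixing* if $d_\Delta(t)\to0$.

### Previous results

Bethuelsen [5, Theorem 2.2] proved that $d_\Delta(t)\to0$ if $\lambda>\lambda_c(\mathbb N)$. His argument gives no rate. On $\mathbb Z^d$ he obtained an exponential rate and cutoff for all $\lambda>\lambda_c(\mathbb Z^d)$ [5, Theorem 2.4].

The result on $\mathbb Z^d$ uses exponential bounds on finite extinction times [10, Theorem I.2.30], which rest on the renormalisation of Bezuidenhout and Grimmett [6]. On general graphs such bounds are known for $\lambda>\lambda_c(\mathbb N)$ [5, Lemma 4.1]. They appear as a hypothesis in van den Berg and Bethuelsen [3, Theorem 1.3].

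On transitive graphs, Aizenman and Jung [1] proved subcritical sharpness. Swart [15] proved that on nonamenable groups survival implies exponential growth. For unoriented Bernoulli percolation, supercritical sharpness on all transitive graphs was proved recently by Diskin, Easo, Radhakrishnan, Sudakov and Tassion [7]. Their proof glues clusters together and uses that connectivity is a symmetric relation. I know of no counterpart for the contact process.

### New results

The constants $c,C\in(0,\infty)$ depend only on $G$ and the infection rates under discussion. They may change from line to line.

**Theorem 1.** *Let $G$ be transitive and $\lambda>\lambda_c(G)$. For every finite nonempty $\Delta$,*
$$d_\Delta(t)\le C|\Delta|e^{-ct}\qquad\text{for all }t\ge C(|\Delta|^3+\operatorname{diam}\Delta).$$
*If $G$ is nonamenable, the bound holds for all $t\ge0$.*

**Theorem 2.** *Let $G$ be transitive and $\lambda>\lambda_c(G)$. For all finite $A\subset V$, $x\in V$ and $t\ge0$,*
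$$P(t<\tau^A<\infty)\le e^{-c(t+|A|)},\qquad P(x\notin\bar\eta_s\text{ for all }s\in[0,t])\le e^{-ct}.$$

Neither theorem assumes unimodularity or local survival.

**Theorem 3.**

*(a) Let $G$ be any graph as above and let $\lambda>\lambda_c(\mathbb N)$. Then $d_\Delta(t)\le C|\Delta|e^{-ct}$ for all finite nonempty $\Delta$ and all $t\ge C\operatorname{diam}\Delta$.*

*(b) For every $\lambda_0\in(0,\lambda_c(\mathbb N))$ there is a graph of bounded degree on which, for every $\lambda\in[\lambda_0,\lambda_c(\mathbb N))$, the process survives but no projection onto a finite nonempty set is φ-mixing.*

Theorem 3(a) answers the first part of Question 4 of [5]. Theorem 2 settles Questions 1 and 2 of [5] for transitive graphs, and the example in Theorem 3(b) shows that their answers change on general graphs. On amenable transitive graphs I do not claim that the waiting time in Theorem 1 is optimal.

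### Method and credit

The derivative of $-\log P(\tau^A<\infty)$ in the parameters counts the places where the finite space-time cluster of $A$ almost connects to infinity. Counting such places is the approach of [7, 8] for percolation.

To bound their number from below, we follow from each point of $A$ its lexicographically first infinite path. This ordering, and the renewal points of Section 5, are adapted from Neuhauser's ancestor hierarchy [13]. The main new estimate is Lemma 6. It leads to an inequality for extinction probabilities that improves itself under iteration.

We combine correlation inequalities with translations as Liggett and Steif do [11]. The Green function comparison in Section 5 goes back to [2].

## 2. Preliminaries

We use the graphical construction [10]. Recovery marks arrive at rate 1 at each vertex, and arrows arrive at rate $\lambda$ along each oriented edge. We call both *marks*, and regard an arrow as located at its tail.

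A *path* from $(x,s)$ is a right-continuous $V$-valued function on $[s,t]$ or $[s,\infty)$ that starts at $x$, jumps only along arrows, and meets no recovery mark after time $s$. We write $S\to\infty$ if an infinite path starts in $S\subset V\times\mathbb R$.

Reversing time and all arrows preserves the law of the marks. This is *self-duality*. In particular, the fields $1\{x\in\bar\eta_t\}$ and $1\{(x,-t)\to\infty\}$ have the same finite-dimensional distributions.

A *region* is a finite union of segments $\{x\}\times[s,t]$ with $s\le t$. A finite set $A\subset V$ is identified with the region $A\times\{0\}$, and $A^{+r}$ denotes its $r$-neighbourhood in $G$. For regions $S$ and $U$, put
$$q(S)=P(S\not\to\infty),\qquad I(S)=-\log q(S),\qquad I(U\mid S)=I(U\cup S)-I(S).$$
Thus $q(A)=P(\tau^A<\infty)$. A subscript indicates the infection rate when needed.

We use two correlation inequalities. The first is Harris's inequality: events that are increasing in the arrows and decreasing in the recovery marks are positively correlated. It shows that the increasing function $I$ is subadditive, and hence
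$$I(A)\le I(A\times[0,1])\le C|A|.\tag{1}$$

The second is the downward FKG property of van den Berg, Häggström and Kahn [4, Section 3], in the space-time form of [3, Lemma 2.1]. It states that any finite family of the variables $1\{z\to\infty\}$ remains positively associated when some of them are conditioned to vanish. Approximating regions by finite sets gives
$$I(U\mid S')\le I(U\mid S)\qquad\text{whenever }S\subset S'.\tag{2}$$
The theorem in [4] applies to arbitrary directed percolation. So (2) also holds when "$\to\infty$" is replaced by "is joined by a path to $W\times\mathbb R$", for a fixed $W\subset V$.

Let $H$ be as in the definition of $d_\Delta$, and let $U^*$ be the time reflection of a region $U$. Then
$$P(\bar\eta\text{ has no infection in }U^*\mid H)\le\sup_{n}e^{-I(U\mid\Delta\times[0,n])}.\tag{3}$$
To see this, suppose first that $H$ prescribes finitely many healthy points and finitely many infected points. By the downward FKG property, dropping the conditions on the infected points can only increase the left side. Then (2) gives (3). General $H$ follow by a monotone class argument.

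For finite $A\subset V$, define the *flux*
$$b(A)=\lambda\sum_{x\in A}\sum_{y\sim x}\Big(1-\frac{q(A\cup\{y\})}{q(A)}\Big).$$

**Lemma 4.** *For all finite $A$, all $T\ge0$ and all $r\ge1$,*
$$I(A\times[0,T])\le I(A)+Tb(A),\qquad I(A^{+r}\mid A)\le C_r\,b(A).$$

*Proof.* Let $B_\delta\supset A$ be the set of vertices reached at time $\delta$ from $A\times[0,\delta]$. Then
$$q(A\times[0,\delta])=Eq(B_\delta)=q(A)\big(1-\delta b(A)+o(\delta)\big).$$
By (2) and time invariance,
$$I(A\times[0,t+\delta])-I(A\times[0,t])\le I(A\times[0,\delta])-I(A)=\delta b(A)+o(\delta).$$
Summing these increments and letting $\delta\to0$ gives the first bound.

For the second, split $A^{+r}$ into at most $C_r$ classes, with distinct points of a class at distance greater than $2r$. Fix a class $U=\{y_1,\dots,y_m\}$ and put
$$v_i=I(\{y_i\}\mid A\cup\{y_1,\dots,y_{i-1}\})\in[0,C].$$
Then $\sum_iv_i=I(U\mid A)$.

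Let $E_i$ be the event that a path from $A\times\{0\}$ reaches $(y_i,1)$ while staying within distance $r$ of $y_i$. These events are independent, and each has probability at least some $p_r>0$. By (2), $I(B_1\mid A)\ge\sum_iv_i1_{E_i}$. The first bound with $T=1$ now gives
$$e^{-b(A)}\le Ee^{-I(B_1\mid A)}\le\prod_i\big(1-p_r(1-e^{-v_i})\big)\le e^{-c_rI(U\mid A)}.$$
Finally, $I(A^{+r}\mid A)\le\sum_UI(U\mid A)$ by (2). ∎

## 3. Counting exits

In Sections 3–5, $G$ is transitive and $\theta=\theta(\lambda)=P(\tau^x=\infty)$.

Let $Q\subset V\times[0,\infty)$ be a deterministic region. Its *tops* are the upper endpoints of its maximal segments. Let $\mathcal E_Q(y,t)$ be the event that some infinite path from $(y,t)$ avoids $Q$ at all times after $t$. Write $e_Q(y,t)$ for its probability, and define
$$\Psi(Q)=\sum_{(v,t)\text{ top}}e_Q(v,t)+\lambda\sum_v\sum_{y\sim v}\int1\{(v,t)\in Q,\ (y,t)\notin Q\}\,e_Q(y,t)\,dt.$$

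**Lemma 5.** *Let $S=A\times[0,T]$ with $A$ finite and $T\ge0$. For $s>0$,*
$$I_{\lambda e^{2s}}(S)\ge s\inf_{Q\supset S}\Psi_\lambda(Q).$$

*Proof.* Let $P_u$ have arrow rate $\lambda e^u$ and recovery rate $e^{-u}$. For an integer $N>T$, let $F_N$ be the event that no path from $S$ reaches time $N$ or leaves $A^{+N}$. It depends only on the marks in a bounded set. Russo's formula for Poisson processes [9, Chapter 19] gives
$$\begin{aligned}-\frac d{du}P_u(F_N)={}&E_u\big[1_{F_N}\#\{\text{recovery marks whose removal destroys }F_N\}\big]\\&+\lambda e^u\sum_v\sum_{y\sim v}\int P_u(F_N\text{ holds, but fails if the arrow }(v,y,t)\text{ is added})\,dt.\end{aligned}$$

Let $\mathcal Q$ be the closure of the set of points reached from $S$. On $F_N$ it is a region containing $S$, and each of its tops carries a recovery mark. Removing the mark at a top $z$ destroys $F_N$ if $\mathcal E_{\mathcal Q}(z)$ holds. Adding an arrow from $\mathcal Q$ to a point $z\notin\mathcal Q$ does the same if $\mathcal E_{\mathcal Q}(z)$ holds.

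The set $\mathcal Q$ is determined by the marks located in it. By the Markov property for stopping sets, the marks outside $\mathcal Q$ are still Poisson given $\mathcal Q$. The events $\mathcal E_{\mathcal Q}(z)$ depend only on those marks. Since $e_Q$ increases with $u$, we obtain for $u\ge0$
$$-\frac d{du}P_u(F_N)\ge E_u[1_{F_N}\Psi_\lambda(\mathcal Q)]\ge P_u(F_N)\inf_{Q\supset S}\Psi_\lambda(Q).$$
Integrate over $u\in[0,s]$ and let $N\to\infty$. Rescaling time turns $P_s$ into the process with rates $\lambda e^{2s}$ and 1, and turns $S$ into $A\times[0,e^{-s}T]\subset S$. ∎

We now order the paths from $(x,0)$. When two paths on the same time interval first differ, one of them uses an arrow and the other does not. Call the one that does not use it *better*. This is a lexicographic total order.

There are almost surely finitely many paths on $[0,t]$. List the vertices of $\eta^x_t$ as $Z^{x,0}_t,Z^{x,1}_t,\dots$ in the order of the best paths that reach them, starting with the best. We call $j$ the *rank* of $Z^{x,j}_t$. The list is determined by the marks up to time $t$.

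If $\tau^x=\infty$, there is a best infinite path $Y^x$. It uses an arrow only when it would otherwise have no infinite continuation. We have
$$Y^x_t=Z^{x,j}_t\quad\Longrightarrow\quad(Z^{x,i}_t,t)\not\to\infty\ \text{ for all }i<j,\tag{4}$$
because otherwise there would be a better infinite path.

Consider the condition
$$\sum_{x\in V}P(Z^{x,j}_t=y)\le1\qquad\text{for all }y,j,t.\tag{U}$$
If $G$ is unimodular, then (U) holds. Indeed, the mass transport principle [12, Chapter 8] shows that the sum equals $P(|\eta^y_t|>j)$.

Put
$$\bar q_j=\sup_{|A|=j}q(A),\qquad R_k=\sum_{0\le j<k}\bar q_j\quad(1\le k\le\infty).$$
The sequence $\bar q_j$ is nonincreasing, and $\bar q_0=1$.

**Lemma 6.** *Assume (U). For every nonempty $A\subset V$, finite or infinite, and every region $Q\subset V\times[0,\infty)$,*
$$\sum_{x\in A}P(\tau^x=\infty,\ Y^x\text{ meets }Q)\le R_{|A|}\,\Psi(Q).$$

*Proof.* Suppose that $Y^x$ meets $Q$, and let $t=\sup\{u:(Y^x_u,u)\in Q\}$. Almost surely no mark occurs at any of the finitely many endpoint times of $Q$. Hence one of the following holds.

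1. The point $(v,t)=(Y^x_t,t)$ is a top of $Q$, and $\mathcal E_Q(v,t)$ occurs.
2. The path uses an arrow from $(v,t)\in Q$ to $(y,t)\notin Q$, and $\mathcal E_Q(y,t)$ occurs.

In either case, let $j$ be the rank of $v$ just before time $t$, with $j=0$ if $t=0$. By (4), none of the $j$ vertices ranked before $v$ is connected to infinity from time $t$.

For fixed $t$, condition on the marks before time $t$. This determines those $j$ vertices. The event that none of them is connected to infinity is decreasing and has probability at most $\bar q_j$. The event $\mathcal E_Q(\cdot,t)$ is increasing. Both depend only on the marks after time $t$. By Harris's inequality, their intersection has conditional probability at most $\bar q_j\,e_Q(\cdot,t)$.

Now sum over the tops, and integrate over the arrows using the Mecke formula [9, Chapter 4]. The left side of the lemma is at most the expression defining $\Psi(Q)$, with the term at $(v,t)$ multiplied by
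$$\sum_{j\ge0}\bar q_jw_j,\qquad\text{where }w_j=\sum_{x\in A}P(Z^{x,j}_t=v).$$
By (U), $w_j\le1$. Also $\sum_jw_j\le|A|$, since $v$ has at most one rank for each $x$. As $\bar q_j$ is nonincreasing, $\sum_j\bar q_jw_j\le R_{|A|}$. ∎

## 4. The extinction probability

**Proposition 7.** *If $\lambda>\lambda_c(G)$, then $I(A)\ge c|A|$ for all finite $A$.*

*Proof.* Fix $\lambda_0\in(\lambda_c,\lambda)$ and write $\lambda=\lambda_0e^{6s_*}$.

*Case 1: (U) fails at some rate in $[\lambda_0,\lambda]$.* By monotonicity it suffices to work at that rate. Choose $j$ and $t$ for which (U) fails. By transitivity, the sum in (U) does not depend on $y$.

Let $X_x$ be the indicator that $Z^{x,j}_t\in A$ and that no path from $(x,0)$ leaves $\{x\}^{+r}$ by time $t$. For a large $r$ that does not depend on $A$, we have $\sum_xEX_x=\mu|A|$ with $\mu>1$. By self-duality, $|\eta^A_t|$ has the law of $\#\{x:\eta^x_t\cap A\ne\emptyset\}$, which is at least $\sum_xX_x$.

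Colour $V$ with finitely many colours, say $\chi$, so that the variables $X_x$ of each colour are independent. For small $\varepsilon>0$, Hölder's inequality gives
$$Ee^{-\varepsilon|\eta^A_t|}\le\exp\Big(-\frac{1-e^{-\varepsilon\chi}}{\chi}\,\mu|A|\Big)\le e^{-\varepsilon|A|}.$$
Thus $(e^{-\varepsilon|\eta^A_{nt}|})_{n\ge0}$ is a supermartingale, and $q(A)\le e^{-\varepsilon|A|}$.

*Case 2: (U) holds throughout $[\lambda_0,\lambda]$.* Put $\theta_0=\theta(\lambda_0)>0$. If $x\in A$ and $Q\supset A\times\{0\}$, then $Y^x$ meets $Q$ whenever it exists. Lemmas 5 and 6 therefore give
$$\bar q_k(\lambda'e^{2s})\le\exp\Big(-\frac{s\,\theta_0\,k}{R_k(\lambda')}\Big)\qquad\text{for }\lambda'\in[\lambda_0,\lambda],\ s>0,\ k\ge1.\tag{5}$$

We first note that $\bar q_k(\lambda_0)\to0$. The event $\{\tau^x=\infty\}$ can be approximated, uniformly in $x$, by an event that depends only on the marks within a bounded distance of $x$. So the number of $x\in A$ with $\tau^x=\infty$ has mean $\theta_0|A|$ and variance $o(|A|^2)$, uniformly in $A$. Chebyshev's inequality gives the claim.

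Now put
$$\varepsilon_i=\varepsilon^{3^i},\qquad s_i=6\theta_0^{-1}\varepsilon_i\log(1/\varepsilon_i)\qquad(i\ge0),$$
where $1/\varepsilon$ is an integer so large that $\sum_is_i\le s_*$. Choose $k_0$ with $\bar q_{k_0}(\lambda_0)\le\varepsilon$, and set $k_{i+1}=k_i/\varepsilon_i$ and $\lambda_{i+1}=\lambda_ie^{2s_i}$.

We claim that $\bar q_{k_i}(\lambda_i)\le\varepsilon_i$ for all $i$. If this holds for $i$, then
$$R_{k_{i+1}}(\lambda_i)\le k_i+\varepsilon_ik_{i+1}=2k_i.$$
By (5),
$$\bar q_{k_{i+1}}(\lambda_{i+1})\le e^{-s_i\theta_0/(2\varepsilon_i)}=\varepsilon_i^3=\varepsilon_{i+1},$$
which proves the claim.

We have $k_{i+1}\le k_0\varepsilon_i^{-3/2}$. For $k_i\le k\le k_{i+1}$ it follows that
$$\bar q_k(\lambda_0e^{2s_*})\le\varepsilon_i\le(k_0/k)^{2/3}.$$
Hence $R_k(\lambda_0e^{2s_*})\le Ck^{1/3}$. By (5), $\bar q_k(\lambda_0e^{4s_*})\le e^{-ck^{2/3}}$, so $R_\infty(\lambda_0e^{4s_*})<\infty$. One more application of (5) gives $\bar q_k(\lambda)\le e^{-ck}$. ∎

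## 5. The flux, and the proof of Theorem 2

We use two standard facts about transitive graphs. First, amenable transitive graphs are unimodular [12, Chapter 8]. Second, one of the following alternatives holds (see [16, Sections 4–5] and [14]).

- The graph has linear or quadratic growth. Then $\mathbb Z$ or $\mathbb Z^2$, respectively, acts freely on it by automorphisms, with finitely many orbits.
- The graph has at least cubic growth. Then it satisfies the Sobolev inequality
$$\|f\|_6^2\le C\sum_{x\sim y}(f(x)-f(y))^2\qquad\text{for }f\in\ell^2(V).\tag{6}$$

Put $a=1$ if $G$ is nonamenable, $a=0$ if $G$ has linear growth, and $a=1/3$ otherwise.

**Proposition 8.** *If $\lambda>\lambda_c(G)$, then $b(A)\ge c|A|^a$ for all finite nonempty $A$.*

*Proof. Nonamenable graphs.* Here $|A^{+r}|\ge(1+c)^r|A|$. By Proposition 7 and (1), there is a fixed $r$ such that $I(A^{+r})-I(A)\ge|A|$ for all $A$. Apply Lemma 4.

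*Linear or quadratic growth.* Let $h$ be a standard generator of the acting group. The group is abelian and has finitely many orbits, so $h$ moves every vertex by at most some fixed distance $r$. Put $A_n=A\cup hA\cup\dots\cup h^nA$. By (2), invariance and Lemma 4,
$$I(A_{n+1})-I(A_n)\le I(h^{n+1}A\mid h^nA)=I(hA\mid A)\le Cb(A).$$
If $A$ meets $k$ orbits of $h$, then $|A_n|\ge nk$, and so $I(A_n)\ge cnk$ by Proposition 7. Letting $n\to\infty$ gives $b(A)\ge ck$. We always have $k\ge1$. For $\mathbb Z^2$, one of the two generators has $k\ge c|A|^{1/2}$.

*Amenable graphs satisfying (6).* Such a graph is unimodular, so (U) holds. Fix $\lambda'\in(\lambda_c,\lambda)$. By Proposition 7, $R_\infty(\lambda')<\infty$. Apply Lemma 5, and Lemma 6 with all of $V$ as the set of starting points. For integers $T\ge1$ this gives
$$I_\lambda(A\times[0,T])\ge c\sum_{x\in V}P_{\lambda'}(\tau^x=\infty,\ Y^x\text{ meets }A\times[0,T]).\tag{7}$$
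We bound the sum from below, working at rate $\lambda'$.

For an integer $n\ge0$, call $(y,n)$ a *renewal point* of $x$ if $Z^{x,0}_n=y$ and $(y,n)\to\infty$. By (4), renewal points lie on $Y^x$. Independence and mass transport give
$$\sum_xP((y,n)\text{ is a renewal point of }x)=\theta\,P(\tau^y>n)\in[\theta^2,1].\tag{8}$$

Suppose that $(y,n)$ is a renewal point. The later vertices of rank 0 are then those of the process started from $(y,n)$. An earlier point $(Z^{x,0}_i,i)$ is a renewal point if and only if some path from it reaches time $n$, and this is determined by the marks up to time $n$. So, given the renewal points up to and including $(y,n)$, the later marks are conditioned only on $(y,n)\to\infty$.

Consequently, on survival, the vertices of successive renewal points form a Markov chain. Its kernel $M$ is invariant under automorphisms. Its row sums are at most 1, and by mass transport so are its column sums. For $y\sim x$,
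$$M(x,y)\ge P(\eta^x_1=\{y\})\ge c.$$

For $s\in(0,1)$, let $f=\sum_{m\ge0}s^mM^m1_A\in\ell^2(V)$. By (6) and Hölder's inequality,
$$\begin{aligned}\langle1_A,f\rangle=\langle f-sMf,f\rangle&\ge\frac s2\sum_{x,y}M(x,y)(f(x)-f(y))^2\\&\ge cs\|f\|_6^2\ge cs|A|^{-5/3}\langle1_A,f\rangle^2.\end{aligned}$$
Letting $s\uparrow1$ gives $\sum_{m\ge0}\langle1_A,M^m1_A\rangle\le C|A|^{5/3}$.

Let $N_x$ count the renewal points of $x$ in $A\times\{0,\dots,T-1\}$. By (8) and the Markov property of the renewal points,
$$\sum_xEN_x\ge\theta^2T|A|,\qquad\sum_xEN_x^2\le2T\sum_{m\ge0}\langle1_A,M^m1_A\rangle\le CT|A|^{5/3}.$$
By Cauchy–Schwarz, $\sum_xP(N_x>0)\ge cT|A|^{1/3}$. Now (7) and Lemma 4 give
$$I_\lambda(A)+Tb_\lambda(A)\ge cT|A|^{1/3}.$$
Let $T\to\infty$. ∎

**Proof of Theorem 2.** Fix $\lambda'\in(\lambda_c,\lambda)$ and put $g(A)=q_{\lambda'}(A)$. By monotonicity, (1) and Proposition 7,
$$q_\lambda(A)\le g(A),\qquad e^{-C|A|}\le g(A)\le e^{-c|A|}.\tag{9}$$
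Let $L_\lambda$ be the generator of the process on finite sets. Since $L_{\lambda'}g=0$, Proposition 8 gives a constant $c_0>0$ such that
$$L_\lambda g(A)=-(\lambda/\lambda'-1)\,b_{\lambda'}(A)\,g(A)\le-c_0|A|^ag(A)\qquad\text{for }A\ne\emptyset.\tag{10}$$
Hence, at rate $\lambda$,
$$g(\eta^A_t)\exp\Big(c_0\int_0^{t\wedge\tau^A}|\eta^A_s|^a\,ds\Big)\quad\text{is a supermartingale.}\tag{11}$$
It follows that
$$P(t<\tau^A<\infty)\le E[g(\eta^A_t);\tau^A>t]\le e^{-c_0t}g(A).\tag{12}$$
Together with (9), this proves the first bound.

For the second, let $B_t$ be the process started from $\{x\}$ with recoveries at $x$ suppressed. It is never empty. Since $g$ is decreasing, (10) remains valid as an upper bound for its generator. Therefore
$$q(\{x\}\times[0,t])=Eq(B_t)\le Eg(B_t)\le e^{-c_0t}.\tag{13}$$
Self-duality completes the proof. ∎

## 6. Proof of Theorem 1

The next lemma holds on every graph of bounded degree. Let $\eta^V$ be the process started from full occupancy at time 0, built from the same marks as $\bar\eta$. With $H$ as in the definition of $d_\Delta$, put
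$$u(s)=\sup_H\max_{y\in\Delta^{+1}}P(y\in\eta^V_s\setminus\bar\eta_s\mid H).$$

**Lemma 9.** $\displaystyle d_\Delta(t)\le2|\Delta|\Big(u(t)+\lambda D\int_t^\infty u(s)\,ds\Big).$

*Proof.* Let $F$ be the event that $\eta^V$ and $\bar\eta$ differ somewhere in $\Delta\times[t,\infty)$. Since $\eta^V$ is independent of $H$,
$$|P(B\mid H)-P(B)|\le P(F\mid H)+P(F).$$
A discrepancy at $x\in\Delta$ is either present at time $t$, or is created later by an arrow from a neighbour that carries a discrepancy. A union bound over vertices and arrows gives the result. ∎

From now on in this section, $G$ is transitive, $\lambda>\lambda_c(G)$, and $g$ is as in (9). Define
$$f_n(A)=e^{-I(A\mid\Delta\times[0,n])},\qquad f=\sup_nf_n\le1.$$
By (2), $f_n$ increases with $n$. A discrepancy at $(y,s)$ means that the set of vertices $x$ with a path from $(x,0)$ to $(y,s)$ is nonempty and disjoint from $\bar\eta_0$. This set is independent of the past and has the law of $\eta^y_s$. So (3) gives
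$$u(s)\le\max_{y\in\Delta^{+1}}E[f(\eta^y_s);\tau^y>s].\tag{14}$$

**Proposition 10.** *If $a>0$, then $f\le e^Kg$ with $K=C|\Delta|^{1/a}$. If $a=0$, then $f\le e^Kg^\beta$ with $K=C(|\Delta|+\operatorname{diam}\Delta)$ and some $\beta\in(0,1]$ that does not depend on $\Delta$.*

*Proof.* Put $\kappa=I(\Delta\times[0,1])\le C|\Delta|$. For $n\ge1$,
$$q(A\cup(\Delta\times[0,n]))\le q(A\cup(\Delta\times[1,n]))=Eq(\eta^A_1\cup(\Delta\times[0,n-1])).$$
Also $q(\Delta\times[0,n])\ge e^{-\kappa}q(\Delta\times[0,n-1])$ by subadditivity. Hence
$$f_n(A)\le e^\kappa Ef_{n-1}(\eta^A_1).\tag{15}$$
Moreover, $f_0(A)\le q(A)/q(\Delta)\le e^\kappa g(A)$.

*The case $a>0$.* Put
$$k=(\kappa/c_0)^{1/a},\qquad\sigma=\inf\{s:|\eta^A_s|\le k\},\qquad N=\lceil\sigma\rceil\wedge n.$$
By (15), the process $e^{\kappa i}f_{n-i}(\eta^A_i)$, $0\le i\le n$, is a submartingale. Therefore
$$f_n(A)\le E[e^{\kappa N}f_{n-N}(\eta^A_N)]\le e^{\kappa+Ck}\,E[e^{\kappa(\sigma\wedge n)}g(\eta^A_{\sigma\wedge n})].$$
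For the second inequality, on $\{\sigma\le n\}$ we used $f_{n-N}\le1\le e^{Ck}g(\eta^A_\sigma)$, and on $\{\sigma>n\}$ we used $f_0\le e^\kappa g$. Before time $\sigma$ we have $c_0|\eta^A_s|^a\ge\kappa$. By (11), the last expectation is thus at most $g(A)$.

*The case $a=0$.* Replace the generator $h$ of $\mathbb Z$ by a large power. We can then partition $V$ into finite *cells* $V_i=h^iV_0$, $i\in\mathbb Z$, so that every edge lies within a cell or joins consecutive cells. Write $V_J=\bigcup_{i\in J}V_i$. Let $\ell$ be $\lambda$ times the number of edges between two consecutive cells. We claim that
$$I(V_1\mid S)\ge\iota:=c_0/(2\ell)\qquad\text{for every region }S\subset V_{(-\infty,0]}\times[0,\infty).\tag{16}$$

Let $p_m(T)$ be the probability that no path joins $V_0\times[0,T]$ to $V_m\times[0,T]$. Self-duality and translation give $p_{-m}(T)=p_m(T)$. By Harris's inequality and (13), for $m\ge1$,
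$$p_m(T)^2\,q(V_{(-m,m)})\le q(V_0\times[0,T])\le e^{-c_0T}.$$

Let $I_m$ be defined like $I$, with the target $(V_{-m}\cup V_m)\times\mathbb R$ in place of infinity. It satisfies (2), and $I_m\to I$ on every region as $m\to\infty$. Put $S_T=V_{(-m,0]}\times[0,T]$, and take $m\ge2$ and $T_0$ so large that $S\subset S_{T_0}$.

For $S_T$ to miss the target, there must be no arrow from $V_{-m+1}$ to $V_{-m}$ during $[0,T]$, and no crossing from $V_0$ to $V_m$ during $[0,T]$. These two events are independent, so
$$I_m(S_T)\ge\ell T-\log p_m(T)\ge(\ell+c_0/2)T-C_m.$$
On the other hand, for $T\ge T_0$, the computation in Lemma 4 gives
$$\begin{aligned}I_m(S_{T+\delta})-I_m(S_T)&\le I_m(S_{T_0+\delta})-I_m(S_{T_0})\\&=\delta\Big(\ell+\lambda\sum_{x\in V_0}\ \sum_{y\in V_1,\,y\sim x}\big(1-e^{-I_m(\{y\}\mid S_{T_0})}\big)\Big)+o(\delta)\\&\le\delta\ell\big(1+I_m(V_1\mid S)\big)+o(\delta).\end{aligned}$$
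The middle line comes from conditioning on the marks in $[0,\delta]$, and the other two use (2). Comparing the two growth rates in $T$ yields $\ell\,I_m(V_1\mid S)\ge c_0/2$. Letting $m\to\infty$ proves (16). The same proof applies with left and right exchanged.

Let $J(A)$ be the number of cells contained in $A$. The set $\Delta$ lies in a block of at most $\operatorname{diam}\Delta+1$ consecutive cells. Add to $\Delta\times[0,n]$ the cells contained in $A$ that lie outside this block, one at a time, moving outwards. By (16), each adds at least $\iota$ to $I$. Hence
$$f_n(A)\le\exp\big(-\iota\,(J(A)-\operatorname{diam}\Delta-1)\big).$$

Choose at least $c|A|$ points of $A$ that are separated by a large fixed distance. Each fills its own cell at time 1 with probability at least $c$, using only nearby marks, and these events are independent. Thus $Ee^{-\iota J(\eta^A_1)}\le e^{-c|A|}$. By (15) and (9),
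$$f(A)\le e^{K-c|A|}\le e^Kg(A)^\beta.$$
This proves the proposition. ∎

**Proof of Theorem 1.** Put $\beta=1$ if $a>0$. By (14), Proposition 10, Jensen's inequality and (12),
$$u(s)\le e^{K-\beta c_0s}.$$
Lemma 9 gives $d_\Delta(t)\le C|\Delta|e^{-\beta c_0t/2}$ for $t\ge2K/(\beta c_0)$. This is the first assertion.

Now let $G$ be nonamenable, so that we may take $K=C|\Delta|\ge1$. By (9) and (10), $L_\lambda g\le-c_1g\log(1/g)$ for some $c_1\in(0,c_0]$. For $\gamma\in(0,1]$, concavity gives
$$L_\lambda g^\gamma\le\gamma g^{\gamma-1}L_\lambda g\le-c_1\gamma g^\gamma\log(1/g).$$
Hence $g(\eta^A_t)^{\gamma(t)}$ is a supermartingale when $\gamma(t)=e^{-c_1t}$.

Choose $t_0$ with $\gamma(t_0)=1/K$. Since $f\le f^{1/K}\le e\,g^{1/K}$, we get $Ef(\eta^A_{t_0})\le e\,g(A)$. For $s\ge t_0$, the Markov property at time $s-t_0$, together with (14) and (12), gives
$$u(s)\le e^{1-c_1(s-t_0)}=eKe^{-c_1s}.$$
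This bound is trivially true for $s<t_0$ as well. Lemma 9 yields $d_\Delta(t)\le C|\Delta|^2e^{-c_1t}$ for all $t\ge0$. Since $d_\Delta\le1$, we have $d_\Delta\le d_\Delta^{1/2}$, and the second assertion follows. ∎

## 7. Proof of Theorem 3

### Part (a)

Let $\lambda>\lambda_c(\mathbb N)$. Every vertex starts an infinite ray, so $\theta_0=\inf_xP(\tau^x=\infty)>0$. We use two estimates from [5, Lemma 4.1 and Proposition 4.4]. There is $\alpha>0$ such that, uniformly in $x$ and $y$,
$$P(t<\tau^x<\infty)\le Ce^{-ct},\tag{17}$$
$$P(\tau^x=\infty,\ y\in\eta^V_t\setminus\eta^x_t)\le Ce^{-ct}\qquad\text{if }\operatorname{dist}(x,y)\le\alpha t.\tag{18}$$

A *trial* follows the descendants of one vertex from a stopping time, and *fails* if they die out. Consider any sequence of trials, each started no earlier than the failure of the previous one. The expected number of trials is at most $1/\theta_0$. Put
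$$W=\sum_{\text{failed trials}}(\text{duration}+2).$$
By (17), $\sup_xE[e^{c(\tau^x+2)};\tau^x<\infty]<1$ for small $c$. The strong Markov property therefore gives $Ee^{cW}\le C$.

First, restart at a fixed $x\in\Delta$ immediately after each failure. If $\Delta\times[0,n]\not\to\infty$, then $W\ge n$. Hence $I(\Delta\times[0,n])\ge cn-C$. By (2), the increments of this sequence are nonincreasing, so each of them is at least $c$.

Adding unit time intervals one at a time, (2) and (3) now give, for every finite $J\subset\{0,1,\dots\}$,
$$P\big(\bar\eta\text{ has no infection in }\Delta\times[i,i+1]\text{ for any }i\in J\mid H\big)\le e^{-c|J|}.$$
Let $X_n$ count the integers $i\in[0,n)$ for which $\bar\eta$ has an infection in $\Delta\times[i,i+1]$. For a small fixed $\varepsilon>0$, a union bound over $J$ gives
$$P(X_n\le\varepsilon n\mid H)\le Ce^{-cn}.$$

Next, run a different sequence of trials from time 0. Start each one at the first available time at which $\bar\eta$ meets $\Delta$, from an infected vertex of $\Delta$. Let $\sigma$ be the starting time of the successful trial, with $\sigma=\infty$ if there is none.

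If $\sigma>n$, then every time in $[0,n]$ at which $\bar\eta$ meets $\Delta$ lies within a failed trial. In that case $X_n\le W$. The bound on $W$ also holds given $H$, because the trials are driven by marks after time 0. Thus $P(\sigma>n\mid H)\le Ce^{-cn}$.

The descendants in a trial are contained in $\bar\eta$. The process $\eta^V$ is contained in the process restarted from full occupancy at the start of that trial. Apply (18) to each trial that starts by time $s/2$, and sum over the trials. This gives $u(s)\le Ce^{-cs}$ whenever $\operatorname{diam}\Delta+1\le\alpha s/2$. None of the constants depends on $\Delta$ or $H$. Lemma 9 completes the proof, after enlarging $C$ to cover bounded $t$. ∎

### Part (b)

Choose $d$ with $\lambda_c(\mathbb Z^d)<\lambda_0$. At rate $\lambda_0$, the process on $\mathbb Z^d$ started from the origin infects the origin at arbitrarily large times with probability $p_0>0$ [6, 10].

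Let $G$ be the ray $\{0,1,\dots\}$ with a box $[-L_n,L_n]^d$ attached by its centre at $x_n=n^2$, for each $n\ge0$. We choose the sizes $L_n$ inductively.

Let $G_n$ consist of the segment $[0,x_n]$, the boxes at $x_0,\dots,x_{n-1}$, and a whole copy of $\mathbb Z^d$ at $x_n$. Let $p_n$ be the probability that the process on $G_n$, started from 0 at rate $\lambda_0$, infects $x_n$ at arbitrarily large times.

Consider $G_{n+1}$ with $L_n=\infty$. It contains $G_n$. Let $F$ be the event that the infection reaches some point $(x_{n+1},t)$ from which paths inside the copy of $\mathbb Z^d$ at $x_{n+1}$ return to $x_{n+1}$ at arbitrarily large times. Whenever $x_n$ is infected, the conditional probability of $F$ is bounded below. By Lévy's zero-one law, $P(F)\ge p_n$.

Each occurrence of $F$ uses only a finite part of the copy of $\mathbb Z^d$ at $x_n$. We can therefore choose a finite $L_n$ such that $p_{n+1}\ge p_n-2^{-n-2}p_0$. The process on $G$ then reaches each $x_n$ with probability at least $p_n\ge p_0/2$. So it survives at rate $\lambda_0$.

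Now let $\lambda_0\le\lambda<\lambda_c(\mathbb N)$. Let $\varepsilon_n$ be the probability that a path inside the segment $[x_n,x_{n+1}]$ joins $\{x_n\}\times[0,1]$ to $\{x_{n+1}\}\times\mathbb R$. The process on $\mathbb N$ dies out, so $\varepsilon_n\to0$.

Let $A_n$ be the finite set formed by $[0,x_{n+1}]$ and the boxes at $x_0,\dots,x_n$. For any vertex $x$ and all large $n$, Harris's inequality gives
$$q(\{x\}\times[0,T])\ge(1-\varepsilon_n)^{T+1}q(A_n).$$
By self-duality, $x$ stays healthy in $\bar\eta$ throughout $[0,T]$ with probability $e^{-o(T)}$.

Suppose that the projection onto some $\Delta\ni x$ were φ-mixing. Put $\rho=P(x\in\bar\eta_0)>0$, and choose $t>0$ with $d_\Delta(t)\le\rho/2$. Successive conditioning gives
$$P(x\notin\bar\eta_{it}\text{ for }i=0,\dots,n)\le(1-\rho/2)^n.$$
This contradicts the subexponential lower bound. ∎
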